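\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsfonts,amssymb,hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\symm}{\mathbf{S}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{A phase transition in the scaling limit of the random Abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the scaling limit of the random Abelian sandpile on $\Z^2$ has two phases. Under strong disorder, the effective equation is uniformly elliptic and the limiting density of sand is H\"older continuous in every domain. Under weak disorder, the equation can be degenerate and the density can jump. The main tool is a multiscale coupling modeled on the Fr\"ohlich--Spencer analysis of the Kosterlitz--Thouless transition.

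As a consequence, for Poisson sandpiles on a sufficiently deep constant background, the critical density on $\Z^2$, the threshold density of large tori, and the onset of dissipation in a large box coincide.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{sandpile} on $\Z^2$ assigns an integer number of grains to each site. A site with four or more grains may \emph{topple} by passing one grain to each neighbor, and the sandpile is \emph{stabilized} by toppling until this is no longer possible \cite{BTW,Dhar}. Large deterministic sandpiles stabilize to patchworks of periodic patterns, in which the density of sand jumps from one patch to the next.

W. Pegden and C. Smart showed that these pictures are governed by an elliptic PDE \cite{PS}, and with L. Levine they described it by an Apollonian circle packing \cite{LPS16,LPS17}. The equation is degenerate, and its degeneracy is what permits the jumps. A. Bou-Rabee proved that random sandpiles are also governed by a degenerate elliptic equation \cite{BR}. His operator is defined implicitly, and he raised the problem of describing it. There was only numerical evidence that it is not always the Laplacian. Earlier, T. Sadhu and D. Dhar had simulated single source sandpiles with grains removed from the background at random \cite{SD}. They saw patches persist under weak noise and disappear under strong noise, and asked whether the density is really discontinuous in the former case. In this paper we prove, for sandpiles in bounded domains, that both behaviors occur.

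Here is an example. Fix a large integer $N$ and an egg-shaped domain $W$ made of two suitable half ellipses. At each site of $nW$, toss $N$ coins of bias $q$ and place one grain for each head. Stabilize, discarding the grains which leave $nW$. If $q<1$ is close to $1$, the limiting density jumps across the segment where the two halves meet. If $q=1/2$, the limiting density is continuous, in this domain and in every other.

In general, let $\eta:\Z^2\to\Z$ be i.i.d., bounded below, and of finite variance. The disorder is strong when
\[
\kappa(\eta):=\sum_{k\in\Z}\bigl|\Prob(\eta(0)=k)-\Prob(\eta(0)=k+1)\bigr|
\]
is small. For a unimodal law, $\kappa$ is twice the largest atom, so it is small for Poisson, binomial, and uniform laws of large variance. Given a bounded Lipschitz domain $W\subset\R^2$, stabilize $\eta$ in $W_n=\Z^2\cap nW$, discarding the grains which leave. The \emph{odometer} $v_n$ counts the topplings at each site, and $s_n$ is the final sandpile. Set $\bar v_n(x)=n^{-2}v_n([nx])$ and $\bar s_n(x)=s_n([nx])$. We write $B^\circ$ for the traceless part of a matrix $B$.

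\begin{theorem}\label{thm:strong}
For all $\epsilon,\alpha\in(0,1)$ there is $\kappa_0>0$ such that the following holds whenever $\kappa(\eta)\le\kappa_0$. There is a nonrandom operator $\bar F_\eta$ on symmetric matrices which is uniformly elliptic, and indeed satisfies
\begin{equation}\label{eq:elliptic}
|\bar F_\eta(A+B)-\bar F_\eta(A)-\Tr B|\le\epsilon|B^\circ|\qquad\text{for all $A,B$.}
\end{equation}
For each $W$, almost surely, $\bar v_n$ converges uniformly to a function $\bar v$. If $\bar F_\eta(0)\le0$, then $\bar v=0$. Otherwise $\bar v$ is positive in $W$ and is the unique viscosity solution of
\[
\bar F_\eta(D^2\bar v)=0\ \text{ in $W$},\qquad\bar v=0\ \text{ on $\partial W$}.
\]
In either case $\bar v\in C^{2,\alpha}_{\rm loc}(W)$, and $\bar s_n$ converges weakly-* in $L^\infty(W)$ to
\[
s=\E\eta(0)+\Delta\bar v\in C^\alpha_{\rm loc}(W).
\]
\end{theorem}

For bounded $\eta$ of mean greater than $3$, the existence of the limit is due to \cite{BR}. The point of the theorem is \eqref{eq:elliptic} and the regularity which follows from it. Both can fail under weak disorder.

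\begin{theorem}\label{thm:weak}
For each integer $N\ge5$ there is $p_N>0$ with the following property. Let $\eta$ be i.i.d.\ with values in $\{0,\dots,N\}$ and $\Prob(\eta(0)\ne N)\le p_N$. Given any measurable $\gamma:\R\to[0,1/2]$, let $g''=\gamma$ with $g(0)=g'(0)=0$, and set
\[
\bar v(x)=1-\tfrac12x_1^2-\tfrac{N-4}{2}x_2^2-g(x_1),\qquad W=\{\bar v>0\}.
\]
Then, almost surely, $\bar v_n\to\bar v$ uniformly in $W$, and $\bar s_n$ converges weakly-* to
\[
s(x)=\E\eta(0)-(N-3)-\gamma(x_1).
\]
\end{theorem}

Here the effective operator vanishes along a segment of rank-one direction. It is therefore not uniformly elliptic, and in particular it is not the Laplacian. The egg corresponds to $\gamma=\frac12\one_{(0,\infty)}$.

Our last result concerns self-organized criticality. A. Fey, L. Levine, and D. Wilson conjectured that the threshold density of the Poisson sandpile on a large torus converges to the critical density on $\Z^2$. They also predicted that the density of the sandpile driven in a large box has a corner at this value \cite[Sections 1--3]{FLW}. We prove these statements when the grains fall on a sufficiently deep background. Deep backgrounds were studied on a fixed finite graph in \cite{Lev}. The empty background, which is the case conjectured in \cite{FLW}, is not covered.

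\begin{theorem}\label{thm:threshold}
For each $\epsilon\in(0,1)$ there is $h_0$ such that, for every integer $h\le-h_0$, there is $\zeta_c\in[0,3]$ with the following properties. Consider i.i.d.\ heights with law $h+\mathrm{Poisson}(\zeta-h)$, where $\zeta>h$.
\begin{enumerate}
\item On $\Z^2$, almost surely, every site topples finitely often if $\zeta<\zeta_c$ and infinitely often if $\zeta>\zeta_c$.
\item On $(\Z/n\Z)^2$, the probability of stabilizing tends to $1$ if $\zeta<\zeta_c$ and to $0$ if $\zeta>\zeta_c$.
\item For $W=(-1,1)^2$, the average of $s_n$ over $W_n$ converges almost surely. The limit equals $\zeta$ if $\zeta<\zeta_c$, and is at most $\zeta_c+\epsilon(\zeta-\zeta_c)$ if $\zeta>\zeta_c$.
\end{enumerate}
\end{theorem}

The difficulty in Theorem \ref{thm:strong} is that the microscopic equation has no uniform ellipticity to pass on. It must come from the noise. Showing that $\bar F_\eta$ is uniformly close to the Laplacian would not suffice, since \eqref{eq:elliptic} must hold for arbitrarily small $B$, and a small change of curvature is felt only at very large scales. Nor does the noise simply put the sandpile in its stationary state, because toppling invariants remember the initial law \cite{HJL}.

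We instead show that this memory can be confined to sparse islands, on which it is insensitive to affine shifts of the odometer. The mechanism is that of J. Fr\"ohlich and T. Spencer \cite{FS}, who group the charges of a Coulomb gas into neutral clusters and gain a constant factor from a spin wave at each scale. Their method was applied to the free field modulo one by C. Garban and A. Sep\'ulveda \cite{GS}, and to the integer-valued membrane model by A. Cipriani, B. Dan, and R. Hazra \cite{CDH}. We need a pointwise inequality for non-Gaussian fields, so we build a coupling in place of their expansion.

\subsection{Outline of the paper}
Section \ref{sec:prelim} fixes notation, and Section \ref{sec:sandpiles} collects deterministic facts about sandpiles. Section \ref{sec:overview} states the coupling theorem and explains its proof. We construct the islands in Section \ref{sec:islands}, test functions adapted to them in Section \ref{sec:flatten}, and the coupling in Section \ref{sec:coupling}. Section \ref{sec:effective} defines $\bar F_\eta$ and proves \eqref{eq:elliptic}. The three theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:remarks} discusses extensions and open questions.

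\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Conventions}
For $x\in\R^2$, $|x|$ is the maximum norm and $|x|_2$ the Euclidean norm. Let $Q_r(x)=\{y\in\Z^2:|y-x|\le r\}$ and $Q_r=Q_r(0)$. For $V\subset\Z^2$, $\partial V$ is the set of sites outside $V$ with a neighbor in $V$, and $\bar V=V\cup\partial V$. We take $0\in\N$. The symmetric $2\times2$ matrices are denoted by $\symm^2$. For $A\in\symm^2$, $|A|$ is the operator norm and $q_A(x)=\frac12x^TAx$.

For a function on the lattice, let
\[
\nabla_if(x)=f(x+e_i)-f(x),\qquad\Delta_if(x)=\nabla_if(x)-\nabla_if(x-e_i),\qquad\Delta=\Delta_1+\Delta_2.
\]
For a function on $\R^2$, $\Delta$ is the usual Laplacian. We write $|\nabla^2f|(x)$ for the largest of those differences $|\nabla_i\nabla_jf(y)|$ which involve only values of $f$ on $Q_1(x)$. A function is \emph{affine on} a set if it agrees there with an affine function.

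Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $[-2,2]$ and to $0$ outside $(-3,3)$, and let $\chi_r(x)=\chi(x_1/r)\chi(x_2/r)$. Suppose that $r\ge10$ and that an affine function $a$ agrees with $f$ at three points $y,y+e_1,y+e_2$ of $Q_{5r}(x)$. Summing differences twice shows that $g=(a-f)\chi_r(\cdot-x)$ satisfies
\begin{equation}\label{eq:taylor}
r^{-2}|g|+|\nabla^2g|\le C\max_{Q_{5r}(x)}|\nabla^2f|.
\end{equation}
The positive constants $C,c$ may vary between occurrences. In Sections \ref{sec:sandpiles}--\ref{sec:coupling} they are absolute.

\subsection{Assumptions}
Throughout, a random sandpile $\eta$ is i.i.d.\ and integer valued, with $\eta\ge\eta_{\min}>-\infty$ and $\E\eta(0)^2<\infty$. We make no assumption on the mean. Our operators are nondecreasing in the Hessian, so supersolutions satisfy $\bar F_\eta(D^2v)\le0$.

\section{Sandpiles}\label{sec:sandpiles}

An integer-valued function $u$, of any sign, is \emph{stabilizing} at $x$ if $\eta(x)+\Delta u(x)\le3$. We often glue such functions by taking minima, using the following observation: if $u'$ is stabilizing at $x$, $u(x)=u'(x)$, and $u\le u'$ at the neighbors of $x$, then $u$ is stabilizing at $x$. We also use the least action principle.

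\begin{prop}[\cite{FLP}]\label{prop:lap}
The odometer of $\eta$ in a finite set $V$ is the least function $\bar V\to\N$ which is stabilizing in $V$. A sandpile on a torus stabilizes if and only if some function is stabilizing at every site.
\end{prop}

The first lemma says that a sparse excess of sand is cheap to remove. It is an integer Alexandroff--Bakelman--Pucci estimate; compare the Monge--Amp\`ere arguments in \cite{BR,KLSS}.

\begin{lemma}\label{lem:abp}
For $\omega:Q_n\to\N$ there is $w:\bar Q_n\to\N$ with $\Delta w+\omega\le0$ in $Q_n$ and $w\le Cn\|\omega\|_{\ell^2}$.
\end{lemma}

\begin{proof}
Let $w$ be the odometer of $3+\omega$ in $Q_n$ and let $H=\max w$. For $p\in\Z^2$ with $4(n+1)|p|<H$, the set $K$ of maximizers of $w(x)-p\cdot x$ lies in $\{w>0\}$. By least action, $\Delta(w-\one_K)(x)+\omega(x)\ge1$ at some site $x$, which must lie in $K$. By integrality, $x$ still maximizes $(w-\one_K)(y)-p\cdot y$, so $\Delta(w-\one_K)(x)\le0$. Hence $\omega(x)\ge1$ and $-\Delta w(x)\le\omega(x)+3$.

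Since $\nabla_iw(x)\le p_i\le\nabla_iw(x-e_i)$, a given $x$ arises from at most $(\omega(x)+4)^2\le25\omega(x)^2$ slopes $p$. Counting slopes gives $(H/(4n+4))^2\le25\|\omega\|_{\ell^2}^2$.
\end{proof}

The second lemma is a form of Dhar's burning test \cite{Dhar} which accepts real-valued subsolutions.

\begin{lemma}\label{lem:sub}
Let $V$ be finite, let $u$ be stabilizing in $V$, and let $f:\bar V\to\R$ satisfy
\[
\eta(x)+\sum_{i=1}^2\bigl(\lfloor\nabla_if(x)\rfloor-\lfloor\nabla_if(x-e_i)\rfloor\bigr)\ge2\qquad\text{for $x\in V$.}
\]
Then $f-u$ attains its maximum over $\bar V$ on $\partial V$.
\end{lemma}

\begin{proof}
Choose a maximizer $x$ with $x_1+x_2$ as large as possible, and suppose $x\in V$. Then $\nabla_if(x)<\nabla_iu(x)$ and $\nabla_if(x-e_i)\ge\nabla_iu(x-e_i)$. As $u$ is integer valued, the left side above is at most $\eta(x)+\Delta u(x)-2\le1$, a contradiction.
\end{proof}

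\section{Method overview}\label{sec:overview}

The set $\{\bar F_\eta\le0\}$ will consist of the matrices $A$ such that some stabilizing function is close to $q_A$. Estimate \eqref{eq:elliptic} says that this set is preserved by adding any $B$ whose trace is slightly negative relative to $|B|$. We deduce this from a statement which does not mention stabilization.

\begin{theorem}\label{thm:coupling}
For each $\epsilon\in(0,1)$ there is $\kappa_0>0$ such that the following holds. Let $\kappa(\eta)\le\kappa_0$, and let $B\in\symm^2$ and $t\in[0,1]$ satisfy $\Tr B+\epsilon|B|\le t$. Let $\eta'$ have the law of $\eta$ plus an independent i.i.d.\ Bernoulli$(t)$ field. For all large $n$, the restrictions of $\eta$ and $\eta'$ to $Q_n$ can be coupled so that, with probability at least $1-Cn^{-4/3}$, there is $k:Q_{n+1}\to\Z$ with
\[
\eta+\Delta k\le\eta'\ \text{ in $Q_n$}\qquad\text{and}\qquad|k-q_B|\le(1+|B|)n.
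\]
\end{theorem}

Without the integer constraint we could take $k=q_B$. The task is to hide the fractional part of $q_B$ in the noise. We replace $\eta$ by a real field $z$ with $\lceil z\rceil=\eta$ and proceed in three steps.
\begin{enumerate}
\item Outside a sparse set, $z$ contains an independent summand $U_x\Delta\delta_x$ with $U_x$ uniform on $[0,1)$. Rotating $U_x$ modulo one absorbs any fractional toppling at $x$ and preserves the law of $z$.
\item The remaining sites are grouped into islands. Around each island we extract three more summands $U\Delta\psi$, where $\psi$ equals $1$, $x_1$, or $x_2$ on the island. These absorb any fractional toppling which is affine there.
\item We deform $q_B$ into a function $\phi$ which is affine on every island and still satisfies $\Delta\phi\le t$.
\end{enumerate}
The dimension matters in the second step. Cutting off a linear function at radius $\lambda$ costs $\|\Delta\psi\|_{\ell^2}^2\approx\lambda^{d-2}$. In the plane, every dyadic annulus therefore gives a fresh chance of success.

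\section{Islands}\label{sec:islands}

We use a standard multiscale decomposition of a sparse set, as in \cite{FS,DRS}, except that an attempt to remove a piece may fail. Let $\ell_0$ be large, and put
\[
\ell_{j+1}=\ell_j^{3/2},\qquad L_j=\ell_j^6,\qquad r_j=\ell_j^7,\qquad R_j=\ell_j^8,\qquad\text{so that }L_{j+1}=\ell_j^9.
\]
Let $J=J(n)$ be the first index with $L_J\ge n^{1/3}$. For large $n$, we have $L_J\le n^{1/2}$ and $J\le C\log\log n$.

In this section, distance is measured either by $|x|$ or by $\max(|x_1|,|x_2|^{1/2})$. The second metric is needed only in Section \ref{sec:weak}. In both, a ball of radius $r\ge1$ has at most $9r^3$ sites.

Given a finite set $S_j$, an \emph{island of level $j$} is a nonempty $I\subset S_j$ of diameter at most $L_j$ whose distance from $S_j\setminus I$ exceeds $L_{j+1}/10$. Its \emph{center} $x_I$ is its lexicographically first site. Distinct islands of level $j$ are disjoint, and hence more than $L_{j+1}/10$ apart. A \emph{hierarchy} is a sequence of finite sets $S_0\supset S_1\supset\cdots$ in which $S_{j+1}$ is obtained from $S_j$ by \emph{removing} some islands of level $j$. An island is always considered together with its level.

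\begin{lemma}\label{lem:islands}
Let $S_0$ be a random finite set whose restrictions to any two sets at distance greater than $2$ are independent, with $\Prob(x\in S_0)\le L_0^{-10}$ for all $x$. Give each pair $(j,x)$ an independent coin which fails with probability at most $L_j^{-10}$. Remove an island $I$ of level $j$ exactly when the coin $(j,x_I)$ succeeds. Then $\Prob(x\in S_j)\le L_j^{-10}$ for all $j$ and $x$. In particular, if $S_0\subset Q_{2n}$, then $\Prob(S_J\ne\emptyset)\le Cn^{-4/3}$.
\end{lemma}

\begin{proof}
The event $\{x\in S_j\}$ depends only on $S_0$ and the coins of levels below $j$ within distance $L_j/5$ of $x$. This follows by induction, since $L_j+L_{j+1}/10+L_j/5\le L_{j+1}/5$.

Suppose $x\in S_{j+1}$. One possibility is that $x$ lies in an island of level $j$ whose coin failed. Otherwise, the sites of $S_j$ within distance $L_j/2$ of $x$ do not form an island, so some $y\in S_j$ has distance in $(L_j/2,L_{j+1}]$ from $x$. For each such $y$, the events $\{x\in S_j\}$ and $\{y\in S_j\}$ are independent. By induction,
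\[
\Prob(x\in S_{j+1})\le(1+9L_{j+1}^3)L_j^{-20}\le L_j^{-15}=L_{j+1}^{-10}.\qedhere
\]
\end{proof}

\section{Flattening functions on islands}\label{sec:flatten}

This section is deterministic. We fix a hierarchy for the maximum norm.

\subsection{Cutting off an affine function}

For an island $I$, let $a_{I,0}=1$, and let $a_{I,i}(x)=(x-x_I)_i$ for $i=1,2$. We cut these functions off without bending them near any island of lower level.

\begin{lemma}\label{lem:psi}
Let $\ell_0$ be large. Let $I$ be an island of level $j$, let $a\in\{a_{I,0},a_{I,1},a_{I,2}\}$, and let $L_j\le\lambda\le r_j/4$. There is $\psi:\Z^2\to\R$, depending on the hierarchy only through $S_0,\dots,S_j$, such that:
\begin{enumerate}
\item $\psi=a$ on $Q_{3\lambda/2}(x_I)$ and $\psi=0$ outside $Q_{7\lambda/2}(x_I)$;
\item $\psi$ is affine on $Q_{2r_i}(x_K)$ for every island $K$ of level $i<j$, removed or not;
\item $\|\Delta\psi\|_{\ell^2}\le C_*$ and $|\psi|\le Cr_j^2$, where $C_*$ is an absolute constant.
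\end{enumerate}
In particular, $\Delta\psi$ is supported in $Q_{4\lambda}(x_I)\setminus Q_\lambda(x_I)$ and vanishes on $S_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: Construction.} Write $D_K=Q_{2r_i}(x_K)$ for an island $K$ of level $i$. Start from $f_j=a\chi_\lambda(\cdot-x_I)$, which satisfies $|\nabla^2f_j|\le C/\lambda$. For $i=j-1,\dots,0$, we construct $f_i$ and affine functions $a_K$ so that $f_i=a_K$ on $D_K$ for every island $K$ with level in $[i,j)$.

Let $K$ have level $i$. If $Q_{4r_i}(x_K)$ meets $D_{K'}$ for some $K'$ with level in $(i,j)$, set $a_K=a_{K'}$. This does not depend on the choice of $K'$. Indeed, if $K'$ and $K''$ both qualify and have levels $m\le m'$, then $D_{K'}$ and $D_{K''}$ are within distance $8r_i\le r_m$. If $m=m'$, this forces $K'=K''$. If $m<m'$, the same rule has already given $a_{K'}=a_{K''}$. When no $K'$ qualifies, let $a_K$ agree with $f_{i+1}$ at $x_K,x_K+e_1,x_K+e_2$. Put
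\[
f_i=f_{i+1}+\sum_{K\text{ of level }i}(a_K-f_{i+1})\chi_{r_i}(\cdot-x_K).
\]
The summands have disjoint supports, and they vanish on the squares $D_{K'}$ of higher level. This completes the induction, and $\psi=f_0$ satisfies (2).

\emph{Step 2: Estimates.} In both cases of the rule, \eqref{eq:taylor} applies to $a_K$. Therefore
\begin{equation}\label{eq:onelevel}
|\nabla^2f_i|(x)\le C\max_{Q_{9r_i}(x)}|\nabla^2f_{i+1}|,
\end{equation}
and $f_i(x)=f_{i+1}(x)$ whenever $f_{i+1}$ is affine on $Q_{9r_i}(x)$. Since $\sum_{i<j}9r_i\le\lambda/2$, this gives (1).

Let $i(x)$ be the largest $i<j$ such that $x$ is within $6r_i$ of the center of an island of level $i$. If there is none, then $\psi=f_j$ on $Q_1(x)$. If $i(x)=i$, the levels above $i$ change nothing on $Q_{10r_i+1}(x)$, and \eqref{eq:onelevel} gives $|\nabla^2\psi|(x)\le C^{i+2}/\lambda$. The centers of level $i$ are $L_{i+1}/10$ apart and $\lambda\ge L_{i+1}$. Hence at most $C\lambda^2(r_i/L_{i+1})^2=C\lambda^2\ell_i^{-4}$ sites of $Q_{4\lambda}(x_I)$ have $i(x)=i$. It follows that
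\[
\|\Delta\psi\|_{\ell^2}^2\le C+\sum_{i\ge0}C^{2i+5}\ell_i^{-4}\le C_*^2.
\]
The bound on $|\psi|$ follows by comparison with a parabola.

Finally, each site of $S_0$ lies in $I$, in an island of lower level, or in $S_j\setminus I$, and the last set is far from $Q_{4\lambda}(x_I)$. So $\Delta\psi=0$ on $S_0$.
\end{proof}

\subsection{Flattening a parabola}

We next flatten $q_B$ on the removed islands while keeping an upper bound on its Laplacian. We cannot now afford to lose a constant factor at each level. Instead, we keep track of the slack in the inequality and borrow only a small fraction of it for each island.

\begin{lemma}\label{lem:phi}
Let $\epsilon\in(0,1)$, and let $\ell_0$ be large depending on $\epsilon$. Suppose that $n$ is large, $S_J=\emptyset$, $t\ge0$, and $\Tr B+\epsilon|B|\le t$. Then there is $\phi:\Z^2\to\R$ which is affine on each removed island and satisfies
\[
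\Delta\phi\le t\qquad\text{and}\qquad|\phi-q_B|\le n|B|.
\]
\end{lemma}

\begin{proof}
For $\omega:\Z^2\to[0,\infty)$ and $\lambda\ge1$, define
\[
\langle\omega\rangle_\lambda(x)=\max\Bigl\{\sum_ym(y)\ :\ m:Q_{10\lambda}(x)\to[0,\infty),\ \sum_ym(y)\one_{Q_\lambda(y)}\le\omega\Bigr\}.
\]
This quantity is monotone, positively homogeneous, and superadditive in $\omega$. It depends only on the values of $\omega$ on $Q_{11\lambda}(x)$.

Let $\epsilon_j=C_0\sum_{i<j}\ell_i^{-1}$, where $C_0$ is an absolute constant chosen below. We take $\ell_0$ large enough that $\epsilon_j\le\epsilon$ for all $j$. For $j=J,\dots,0$ we construct $f_j$ and $\omega_j\ge0$ such that:
\begin{enumerate}
\item[(a)] $f_j$ is affine on each island removed at level $j$ or higher;
\item[(b)] $|\nabla^2f_j|\le\langle\omega_j\rangle_{R_i}$ for every $i<j$;
\item[(c)] $\Delta f_j+\epsilon_j\omega_j\le t$.
\end{enumerate}
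Start with $f_J=q_B$ and $\omega_J\equiv|B|$. Suppose $f=f_{j+1}$ and $\omega=\omega_{j+1}$ are given, and drop the subscript from $\ell_j,r_j,R_j$. In Steps 1--3 we treat one island $I$ removed at level $j$, in coordinates for which $x_I=0$.

\emph{Step 1: Two barriers.} For $y\in Q_{11R}$, let
\[
T(\xi)=e^{-2|\xi|_2^2}-e^{-1800},\qquad\tau(x)=R\,T((x-y)/R),\qquad b_y=\max(\tau,0)^2.
\]
The function $b_y$ is positive exactly on $\mathcal B_y=\{x:|x-y|_2<30R\}$, which contains $Q_{5R}$. We claim that
\begin{equation}\label{eq:bump}
\Delta b_y\ge c\one_{\mathcal B_y}-C\one_{Q_R(y)},\qquad|\nabla^2b_y|\le C\langle\one_{\mathcal B_y}\rangle_\lambda\quad\text{for }1\le\lambda\le R.
\end{equation}
Indeed, $|\nabla^2b_y|$ is bounded and vanishes at distance greater than $1$ from $\mathcal B_y$. Every site within distance $1$ of $\mathcal B_y$ is within $10\lambda$ of the center of a square of radius $\lambda$ contained in $\mathcal B_y$. This gives the second bound, and also the first bound on $Q_R(y)$. Outside $\mathcal B_y$, the function $b_y$ is minimal, so $\Delta b_y\ge0$. Finally, $\Delta T$ and $|DT|$ are bounded below by a positive constant on $\{1\le|\xi|_2\le30\}$. For $x\in\mathcal B_y\setminus Q_R(y)$ and $R$ large, this gives
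\[
\Delta b_y(x)\ge2\tau(x)\Delta\tau(x)+\sum_{x'\sim x}\max(\tau(x')-\tau(x),0)^2\ge c.
\]

Next, let $p:\Z\to\R$ be even, with $p(0)=0$ and second difference $\one_{\{r\le|\cdot|\le4r\}}$. Its increments are bounded by $4r$. Set
\[
P(x)=\chi_R(x)\bigl(p(x_1)+p(x_2)\bigr),\qquad X=\bigcup_{i=1}^2\{x:r\le|x_i|\le4r\},\qquad Z=\{x:|x|<r\}.
\]
We call $Z$ the \emph{core} of $I$. It contains $I$ and is disjoint from $X$, while $Q_{4r}\setminus Z\subset X$. Also, $P=0$ within distance $1$ of $Z$. Since $r/R=\ell^{-1}$, the product rule gives
\begin{equation}\label{eq:cross}
\Delta P\ge\chi_R\one_X-C\ell^{-1}\one_{Q_{4R}},\qquad|\nabla^2P|\le\chi_R\one_X+C\ell^{-1}\one_{Q_{4R}}.
\end{equation}

\emph{Step 2: The correction.} Let $M=\max_{Q_{5r}}|\nabla^2f|$. By (b) for $f_{j+1}$, there is $m:Q_{11R}\to[0,\infty)$ with
\[
\sum_ym(y)=M\qquad\text{and}\qquad\sum_ym(y)\one_{Q_R(y)}\le\omega\one_{Q_{12R}}.
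\]
For absolute constants $K_1,K_2$ to be chosen, let $\tilde f=f-K_2\ell^{-1}\sum_ym(y)b_y$. Once $\ell_0$ is large, $|\nabla^2\tilde f|\le2M$ on $Q_{5r}$. Let $a$ be the affine function agreeing with $\tilde f$ at $0,e_1,e_2$, and let $g=(a-\tilde f)\chi_r$. By \eqref{eq:taylor},
\begin{equation}\label{eq:g}
|\nabla^2g|\le C_1M\one_{Q_{4r}},
\end{equation}
where $C_1$ does not depend on $K_1,K_2$. Define
\[
g_I=g-K_1MP-K_2\ell^{-1}\sum_ym(y)b_y,\qquad w_I=M\chi_R\one_X+\ell^{-1}\sum_ym(y)\one_{\mathcal B_y}.
\]
Then $f+g_I=a$ within distance $1$ of $Z$.

The second term of $w_I$ equals $M/\ell$ on $Q_{5R}$, and $\one_{Q_{4r}}\le\chi_R\one_X$ outside $Z$. So, outside $Z$, estimates \eqref{eq:bump}--\eqref{eq:g} give
\[
\Delta g_I\le(2C_1-K_1)M\chi_R\one_X+(CK_1-cK_2)\ell^{-1}\sum_ym(y)\one_{\mathcal B_y}+CK_2\ell^{-1}\omega\one_{Q_{12R}}.
\]
Choosing $K_1$, then $K_2$, and then $C_0$ large, we obtain
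\begin{equation}\label{eq:slack}
\Delta g_I\le-w_I+C_0\ell^{-1}\omega\one_{Q_{12R}}\qquad\text{outside $Z$.}
\end{equation}

\emph{Step 3: Second differences of the correction.} Let $\lambda=R_i$ with $i<j$, so that $\lambda\le r/\ell$. For $x\in X\cap Q_{4R}$, there is a square $Q_\lambda(x')\subset X\cap Q_{5R}$ with $|x'-x|\le2\lambda$. On this square $\chi_R\ge\chi_R(x)-\ell^{-1}$, and hence $w_I\ge M\chi_R(x)$. Thus $M\chi_R\one_X\le\langle w_I\rangle_\lambda$. We also have $M\ell^{-1}\one_{Q_{4R}}\le\langle w_I\rangle_\lambda$. By \eqref{eq:bump}--\eqref{eq:g} and superadditivity, there is an absolute constant $C_2$ with
\begin{equation}\label{eq:control}
|\nabla^2g_I|\le C_2\langle w_I\rangle_\lambda\ \text{ outside $Z$},\qquad|\nabla^2(f+g_I)|\le C_2M\ \text{ on $Q_{2r}$}.
\end{equation}

\emph{Step 4: Closing the induction.} The functions $g_I$ and $w_I$ are supported in $Q_{50R}(x_I)$. This square is far from $S_j\setminus I$ and from the corresponding squares of the other islands. Summing over the islands removed at level $j$, put
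\[
f_j=f+\sum_Ig_I,\qquad
\omega_j=\begin{cases}0&\text{on the cores,}\\ \omega+C_2\sum_Iw_I&\text{elsewhere.}\end{cases}
\]
Property (a) holds, since the islands removed at higher levels lie in $S_{j+1}$, where $f_j=f$.

On a core, $|\nabla^2f_j|=0$ and $\omega_j=0$, so (b) and (c) hold there because $t\ge0$. Off the cores, (c) follows from \eqref{eq:slack} once $C_2\epsilon_j\le1$, since $\epsilon_j+C_0/\ell=\epsilon_{j+1}$.

It remains to check (b) off the cores. If $x\in Q_{2r}(x_I)$, the square from Step 3 avoids the core and $\omega_j\ge C_2M$ on it, so the second bound in \eqref{eq:control} applies. If $x$ lies in none of the squares $Q_{2r}(x_I)$, then $Q_{11\lambda}(x)$ meets no core. In that case (b) follows from the induction hypothesis, the first bound in \eqref{eq:control}, and superadditivity.

Take $\phi=f_0$. At each step $|\nabla^2g_I|\le CM$ and $|g_I|\le CMR^2$. Hence $|\nabla^2f_j|\le C^{J-j}|B|$ and $|\phi-q_B|\le JC^JR_{J-1}^2|B|$. Since $R_{J-1}^2\le n^{8/9}$, this is at most $n|B|$ for large $n$.
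\end{proof}

\section{The coupling}\label{sec:coupling}

\subsection{Extracting a summand}

The following is a splitting argument in the style of \cite{Num}. A \emph{$\theta$-coin} is a $\{0,1\}$-valued random variable which equals $0$, or \emph{fails}, with probability $\theta$.

\begin{lemma}\label{lem:split}
Let $Z$ be a random vector with density $\varphi$, and let $\Xi$ be a random vector with values in a compact set $H$. Suppose that $\underline\varphi(z)=\inf_{h\in H}\varphi(z+h)$ has integral at least $1-\theta$. Then $Z$ has the law of $Y+\beta\Xi$, where $\beta$ is a $\theta$-coin and $(Y,\beta)$ is independent of $\Xi$.
\end{lemma}

\begin{proof}
Let $\varphi_1\le\underline\varphi$ be the multiple of $\underline\varphi$ with integral $1-\theta$. Then $\varphi_0(z)=\varphi(z)-\E\varphi_1(z-\Xi)$ is nonnegative and has integral $\theta$. Let $(Y,\beta)$ have joint density $(z,i)\mapsto\varphi_i(z)$.
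\end{proof}

Let $\nu_\sigma$ have density $\sigma^{-1}\cos^2(\pi z/2\sigma)$ on $[-\sigma,\sigma]$. This density is $C^1$ on $\R$ and has Fisher information $\pi^2/\sigma^2$.

\begin{lemma}\label{lem:direction}
Let $E$ be finite, and let $h\in\R^E$ satisfy $\pi\|h\|_{\ell^2}\le\theta\sigma$. An i.i.d.\ $\nu_\sigma$ vector in $\R^E$ has the law of $Y+\beta Uh$, where $\beta$ is a $\theta$-coin and $U$ is uniform on $[0,1)$ and independent of $(Y,\beta)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:split} to $\Xi=Uh$. The coordinate scores are independent and centered, so
\[
\int(\varphi-\underline\varphi)\le\int\!\!\int_0^1|h\cdot D\varphi(z+uh)|\,du\,dz=\E|h\cdot D\log\varphi(Z)|\le\frac{\pi}{\sigma}\|h\|_{\ell^2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:coupling}}

Given $\epsilon$, take $\ell_0$ large and set
\[
\theta=L_0^{-10}/6,\qquad\sigma=\pi\max(C_*,5)/\theta,\qquad\kappa_0=\theta/(12\sigma).
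\]
Let $z=\eta-V$, where $V$ is an independent i.i.d.\ field, uniform on $[0,1)$. Then $\lceil z\rceil=\eta$, and $\lceil z+t\rceil$ has the law of $\eta'$. We construct a convenient version of $z$.

\emph{Step 1: Free sites.} The density $\varphi$ of $z(0)$ is a step function of total variation $\kappa(\eta)$. For $H=[-6\sigma,6\sigma]$, this gives $\int(\varphi-\underline\varphi)\le12\sigma\kappa(\eta)\le\theta$. Applying Lemma \ref{lem:split} independently at each site, we write
\begin{equation}\label{eq:z}
z=Y^0+b\,(\xi^0+\xi^1+\dots+\xi^5).
\end{equation}
Here $b$ is a field of independent $\theta$-coins, and $\xi^0,\dots,\xi^5$ are i.i.d.\ $\nu_\sigma$ fields, independent of each other and of $(Y^0,b)$.

The \emph{star} of $x$ consists of $x$ and its four neighbors. For each $i\in\{1,\dots,5\}$, the stars of the sites with $x_1+2x_2\equiv i\pmod5$ tile $\Z^2$. Apply Lemma \ref{lem:direction} to $\xi^i$ on each of these stars, with $h=\Delta\delta_x$. We obtain
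\[
\xi^1+\dots+\xi^5=Y^1+\sum_x\beta_xU_x\Delta\delta_x,
\]
where the $\beta_x$ are independent $\theta$-coins and the $U_x$ are independent uniform variables, independent of $Y^1$ and the coins. Call $x$ \emph{free} if $\beta_x=1$ and $b=1$ on the star of $x$. Let $S_0$ be the set of sites of $Q_{n+1}$ which are not free. It satisfies the hypotheses of Lemma \ref{lem:islands}.

\emph{Step 2: Trials.} We sample $\xi^0$ and the hierarchy together. Suppose $S_0,\dots,S_j$ have been constructed, where $j<J$, and let $m_j=\lfloor\frac13\log_4\ell_j\rfloor$. Each island $I$ of level $j$ is given $3m_j$ \emph{trials}, indexed by $0\le m<3m_j$. Trial $m$ has \emph{type} $i=m\bmod3$. It uses the function $\psi$ of Lemma \ref{lem:psi} with $a=a_{I,i}$ and $\lambda=4^mL_j$. On the support $E$ of $\Delta\psi$, use Lemma \ref{lem:direction} and fresh randomness to sample
\[
\xi^0|_E=Y+\beta U\Delta\psi.
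\]
The trial succeeds if $\beta=1$. We remove $I$ if it has a successful trial of each type. After level $J-1$, fill in the remaining values of $\xi^0$ independently with law $\nu_\sigma$.

The sets $E$ are pairwise disjoint. For one island, they lie in disjoint annuli inside $Q_{r_j}(x_I)$. These squares are disjoint for different islands of the same level. For trials of different levels, disjointness follows from Lemma \ref{lem:psi}(2). Moreover, each $E$ is determined by the past, and given the past, $\xi^0|_E$ is i.i.d.\ with law $\nu_\sigma$. Hence $\xi^0$ is an i.i.d.\ $\nu_\sigma$ field independent of the other variables in \eqref{eq:z}, as required.

The trial coins are $\theta$-coins whatever $\psi$ is. They can therefore be drawn in advance for every $(j,x,m)$, with $Y$ sampled afterwards from its conditional law. An island fails to be removed with probability at most $3\theta^{m_j}$. This is at most $L_j^{-10}$ for large $\ell_0$, because $m_j\ge\frac15\log\ell_j$. By Lemma \ref{lem:islands},
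\[
\Prob(S_J\ne\emptyset)\le Cn^{-4/3}.
\]

For a removed island $I$, let $\psi_{I,i}$ and $U_{I,i}$ come from its first successful trial of type $i$. Let $\mathbf U$ list all the $U_{I,i}$, together with the $U_x$ for $x\in Q_{n+1}\setminus S_0$, and put
\[
\Psi(\mathbf U)=\sum_{I,i}U_{I,i}\psi_{I,i}+\sum_{x\in Q_{n+1}\setminus S_0}U_x\delta_x.
\]
Let $\mathcal G$ be generated by all the coins, all the variables $Y$, the filled-in values of $\xi^0$, and the uniform variables not listed in $\mathbf U$. No uniform variable $U$ was used to make a decision or to sample a variable $Y$. So, given $\mathcal G$, the entries of $\mathbf U$ are independent and uniform.

We have $b=1$ on the stars of free sites. Within $Q_n$, we also have $b=1$ on the supports of the $\Delta\psi_{I,i}$, since these avoid $S_0$. Thus \eqref{eq:z} becomes
\[
z=z^*+\Delta\Psi(\mathbf U)\qquad\text{in $Q_n$},
\]
where $z^*$ is $\mathcal G$-measurable.

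\emph{Step 3: Rotation.} If $S_J\ne\emptyset$, let $\mathbf U'=\mathbf U$. Otherwise, let $\phi$ be the function from Lemma \ref{lem:phi}, which is $\mathcal G$-measurable. We choose $\mathbf U'$ so that
\[
k=\phi+\Psi(\mathbf U')-\Psi(\mathbf U)
\]
is integer valued on $Q_{n+1}$.

Go through the removed islands in decreasing order of level. On such an island $I$, the functions $\delta_x$ in $\Psi$ vanish, and so do the functions $\psi_{K,i}$ for $K\ne I$ of the same or lower level. The function $\phi$ and the $\psi_{K,i}$ of higher level are affine on $I$. Hence the terms of $k$ already chosen add up on $I$ to $\sum_ic_ia_{I,i}$ for some real $c_i$. Set $U'_{I,i}=U_{I,i}-c_i\bmod1$. Since $\psi_{I,i}=a_{I,i}$ is integer valued on $I$, so is $k$. The removed islands cover $S_0$. Finally, at each $x\in Q_{n+1}\setminus S_0$, rotate $U_x$ to make $k(x)$ an integer.

Each entry of $\mathbf U$ was rotated by an amount depending only on $\mathcal G$ and earlier entries. So $\mathbf U'$ has the same conditional law as $\mathbf U$, and $z'=z^*+\Delta\Psi(\mathbf U')$ has the same law as $z$ in $Q_n$. When $S_J=\emptyset$,
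\[
z+\Delta k=z'+\Delta\phi\le z'+t\qquad\text{in $Q_n$}.
\]
Taking ceilings gives $\eta+\Delta k\le\eta'$, where $\eta'=\lceil z'+t\rceil$. Lastly, for large $n$,
\[
|k-q_B|\le n|B|+1+C\sum_{j<J}r_j^2\le(1+|B|)n.
\]
This proves the theorem. \qed

\section{The effective equation}\label{sec:effective}

We need unbounded heights and arbitrary densities, which lie outside the hypotheses of \cite{BR}. We therefore give a short direct construction of the operator. As in \cite{PS}, it is based on gluing stabilizing functions.

\subsection{Finding the effective equation}

Define
\[
d_n(A)=n^{-2}\min\bigl\{\max_{\bar Q_n}|u-q_A|:\ u\text{ is stabilizing in }Q_n\bigr\},
\]
and let $\Gamma_\eta$ be the set of $A\in\symm^2$ such that $d_n(A)\to0$ in probability. Since $|d_n(A)-d_n(A')|\le C|A-A'|$, this set is closed.

An \emph{$A$-well} at $x$ is a function $u:\bar Q_m(x)\to\Z$, for some integer $m\ge1$, which is stabilizing in $Q_m(x)$ and satisfies
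\[
u(x)=0,\qquad u(y)\ge q_A(y-x)+5m\quad\text{for }y\in\partial Q_m(x).
\]
The set of sites which have an $A$-well is stationary.

\begin{lemma}\label{lem:wells}
If the origin almost surely has an $A$-well, then $A\in\Gamma_\eta$. Moreover, almost surely, $d_n(A)\to0$ for every $A\in\Gamma_\eta$.
\end{lemma}

\begin{proof}
Fix $M$, and call $x$ good if it has an $A$-well $u$ with $m\le M$ and $|u|\le M$. For good $x$, let $p\in\Z^2$ be nearest to $Ax$ and set
\[
u_x(y)=u(y)+p\cdot(y-x)+\lceil q_A(x)\rceil-1.
\]
Then $u_x<\lceil q_A\rceil$ at $x$, $u_x\ge\lceil q_A\rceil$ on $\partial Q_m(x)$, and $|u_x-q_A|\le C_{A,M}$. Let $\hat u$ be the pointwise minimum of $\lceil q_A\rceil$ and all the $u_x$, each on its own square. It is stabilizing wherever $\hat u<\lceil q_A\rceil$, which includes every good site. Elsewhere $\Delta\hat u\le\Tr A+4$.

Apply Lemma \ref{lem:abp} to $\omega=\max(\eta+\Delta\hat u-3,0)$. The ergodic theorem gives, almost surely,
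\[
\limsup_nd_n(A)\le C\,\E\bigl[(|\eta(0)|+|\Tr A|+1)^2;\ 0\text{ is not good}\bigr]^{1/2}.
\]
Sending $M\to\infty$ shows that $d_n(A)\to0$ almost surely.

If $A\in\Gamma_\eta$ and $\delta>0$, then the origin almost surely has an $(A-\delta\Id)$-well. Thus $d_n(A-\delta\Id)\to0$ almost surely. The second claim follows from separability and the Lipschitz bound on $d_n$.
\end{proof}

Lemma \ref{lem:abp} with $\omega=\max(\eta,0)$ shows that the origin almost surely has a $(-C_\eta\Id)$-well for some constant $C_\eta$. So $\Gamma_\eta$ is nonempty. Summing $\eta+\Delta u\le3$ against a smooth bump shows that
\begin{equation}\label{eq:trace}
\Tr A+\E\eta(0)\le3\qquad\text{for }A\in\Gamma_\eta.
\end{equation}
We define
\[
\bar F_\eta(A)=\inf\{\tau\in\R:A-\tfrac\tau2\Id\in\Gamma_\eta\}.
\]

\subsection{Uniform ellipticity}

For the rest of the section, fix $\epsilon\in(0,1)$ and assume $\kappa(\eta)\le\kappa_0$, where $\kappa_0$ is given by Theorem \ref{thm:coupling} for $\epsilon/2$.

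\begin{lemma}\label{lem:elliptic}
The operator $\bar F_\eta$ is finite, satisfies \eqref{eq:elliptic}, and has $\{\bar F_\eta\le0\}=\Gamma_\eta$. If $\kappa(\tilde\eta)\le\kappa_0$ and $\tilde\eta$ stochastically dominates $\eta$ plus an independent i.i.d.\ Bernoulli$(t)$ field, then
\begin{equation}\label{eq:monotone}
\bar F_{\tilde\eta}\ge\bar F_\eta+(1-\epsilon)t.
\end{equation}
\end{lemma}

\begin{proof}
In Theorem \ref{thm:coupling}, if $u$ is stabilizing for $\eta'$, then $u+k$ is stabilizing for $\eta$. Also, a function which stabilizes a sandpile stabilizes any smaller one. Therefore
\begin{equation}\label{eq:cone}
\Gamma_{\tilde\eta}+B\subset\Gamma_\eta\qquad\text{whenever}\qquad\Tr B+\tfrac\epsilon2|B|\le t.
\end{equation}

First take $t=0$ and $\tilde\eta=\eta$. Since $\Gamma_\eta$ is closed, nonempty, and satisfies \eqref{eq:trace}, we see that $\bar F_\eta$ is finite and $\{\bar F_\eta\le0\}=\Gamma_\eta$. For any $B$, inclusion \eqref{eq:cone} applies to $B^\circ-\frac\epsilon2|B^\circ|\Id$. Hence $\bar F_\eta(A+B^\circ)\le\bar F_\eta(A)+\epsilon|B^\circ|$ for all $A$. Using this also for $-B^\circ$, along with $\bar F_\eta(A+\frac\tau2\Id)=\bar F_\eta(A)+\tau$, gives \eqref{eq:elliptic}.

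For \eqref{eq:monotone}, take $B=\frac12(1-\epsilon)t\,\Id$ in \eqref{eq:cone}.
\end{proof}

\subsection{Limits of odometers}

\begin{lemma}\label{lem:viscosity}
The following holds almost surely. Let $O\subset\R^2$ be open. Let $v_n$ be the odometer, in a finite set containing $\Z^2\cap nO$, of a sandpile which agrees with $\eta$ on $\Z^2\cap nO$. Suppose that, along a subsequence, $\bar v_n$ converges locally uniformly in $O$ to a continuous function $v$. Then, in the viscosity sense,
\[
\bar F_\eta(D^2v)\le0\ \text{ in $O$},\qquad\bar F_\eta(D^2v)\ge0\ \text{ in $O\cap\{v>0\}$}.
\]
\end{lemma}

\begin{proof}
By the ergodic theorem, almost surely, for every rational $A$ and every rational square $D$, the fraction of sites of $nD$ which have an $A$-well converges to the probability of this event. We assume this, together with the last conclusion of Lemma \ref{lem:wells}.

Suppose a smooth $\varphi$ touches $v$ from below at $x_0$, and let $A<D^2\varphi(x_0)$ be rational. For some small $r,\delta>0$,
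\[
v(x)\ge v(x_0)+D\varphi(x_0)\cdot(x-x_0)+q_A(x-x_0)+\delta\qquad\text{when }|x-x_0|=r.
\]
Let $p\in\Z^2$ be nearest to $nD\varphi(x_0)$, and let $D$ be a sufficiently small rational square containing $x_0$. For large $n$ in the subsequence and every site $x\in nD$, the function $y\mapsto v_n(y)-v_n(x)-p\cdot(y-x)$ is an $A$-well at $x$ with $m=\lfloor rn\rfloor$. So $A$-wells have probability one, and $A\in\Gamma_\eta$. As $\Gamma_\eta$ is closed, $\bar F_\eta(D^2\varphi(x_0))\le0$.

Now suppose $\varphi$ touches $v$ from above at $x_0$, with $v(x_0)>0$ and $\bar F_\eta(D^2\varphi(x_0))<0$. Then $A=D^2\varphi(x_0)+\delta\Id\in\Gamma_\eta$ for some $\delta>0$. There are a small square $D$ centered at $x_0$ and a quadratic polynomial $q$ with Hessian $A$ such that
\[
q>0\ \text{ on $\bar D$},\qquad q>v\ \text{ on $\partial D$},\qquad q(x_0)<v(x_0).
\]
Since $d_n(A)\to0$, adding integer affine functions produces $u_n=n^2q(\cdot/n)+o(n^2)$ which are stabilizing in $nD$. For large $n$ in the subsequence, replacing $v_n$ by $\min(v_n,u_n)$ in $nD$ contradicts Proposition \ref{prop:lap}.
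\end{proof}

\section{Proofs of the Theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:strong}}\label{sec:strong}

Let $p=2/(1-\alpha)$, and let $C_p$ be the constant in the Calder\'on--Zygmund inequality $\|D^2w\|_{L^p}\le C_p\|\Delta w\|_{L^p}$ for compactly supported $w$ \cite[Chapter 9]{GT}. We may decrease $\epsilon$ so that $\epsilon C_p\le1/2$. Take $\kappa_0$ and $\bar F_\eta$ from Section \ref{sec:effective}.

\emph{Compactness.} In $W_n$ we have $\min(\eta,0)\le s_n\le3$. Hence $|\Delta v_n|\le|\eta|+3$ there, and $\|\Delta v_n\|_{\ell^2(W_n)}=O(n)$ almost surely. Let $G$ be the lattice potential kernel, normalized by $\Delta G=\delta_0$. It satisfies $G(x)=\frac1{2\pi}\log|x|_2+\text{const}+O(|x|^{-2})$ \cite[Section 4.4]{LL}. Put
\[
\tilde v_n=\bigl(G-\tfrac1{2\pi}\log n\bigr)*(\one_{W_n}\Delta v_n).
\]
By Cauchy--Schwarz, the rescalings of $\tilde v_n$ are bounded and asymptotically equicontinuous on bounded sets. The difference $v_n-\tilde v_n$ is harmonic in $W_n$ and equals $-\tilde v_n$ on $\partial W_n$. By the exterior cone condition and the interior difference estimate for harmonic functions, its rescalings are also bounded and asymptotically equicontinuous. So every subsequence of $\bar v_n$ has a further subsequence converging uniformly to a continuous $v\ge0$ which vanishes outside $W$.

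\emph{Identification.} We use Lemma \ref{lem:viscosity} and the comparison principle for uniformly elliptic equations \cite[Chapter 5]{CC}. If $\bar F_\eta(0)\le0$, comparison with $0$ on $\{v>0\}$ gives $v=0$. If $\bar F_\eta(0)>0$, then $0$ cannot touch $v$ from below in $W$. So $v>0$ in $W$, and $v$ is the unique solution of the Dirichlet problem. Thus the whole sequence converges to a deterministic $\bar v$. The functions $s_n=\eta+\Delta v_n$ are uniformly bounded. Summation by parts and the law of large numbers give weak-* convergence to $s=\E\eta(0)+\Delta\bar v$.

\emph{Regularity.} We may assume $\bar F_\eta(0)>0$. Since $\Delta\bar v$ is bounded, $\bar v\in W^{2,p}_{\rm loc}(W)$. In particular, $\bar v$ is twice differentiable almost everywhere and satisfies its equation almost everywhere. By \eqref{eq:elliptic}, the difference $w=\bar v(\cdot+y)-\bar v$ satisfies $|\Delta w|\le\epsilon|D^2w|$. For $\varphi\in C_c^\infty(W)$ and small $y$,
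\[
\|D^2(\varphi w)\|_{L^p}\le\epsilon C_p\|D^2(\varphi w)\|_{L^p}+C_{\varphi,p}\|w\|_{W^{1,p}(\operatorname{supp}\varphi)}.
\]
The last term is $O(|y|)$, and the first term on the right can be absorbed. Hence $\bar v\in W^{3,p}_{\rm loc}(W)\subset C^{2,\alpha}_{\rm loc}(W)$. \qed

\subsection{Proof of Theorem \ref{thm:weak}}\label{sec:weak}

It suffices to show that, almost surely, $v_n=n^2\bar v(\cdot/n)+O(n)$ in $W_n$. The claim about $\bar s_n$ then follows as above. Let
\[
u_0(x)=n^2-\tfrac12x_1(x_1+1)-\tfrac{N-4}2x_2(x_2+1).
\]
This function is integer valued, with $\Delta_1u_0=-1$ and $\Delta_2u_0=-(N-4)$.

\emph{Upper bound.} Let $g_n:\Z\to\Z$ have $g_n(0)=0$ and $g_n(m+1)-g_n(m)=\lfloor ng'(m/n)\rfloor$. It is convex and $\eta\le N$, so $u_0(x)-g_n(x_1)$ is stabilizing. On $\bar W_n$ this function equals $n^2\bar v(x/n)+O(n)$. Adding an integer of order $n$ makes it nonnegative there, and least action gives the upper bound.

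\emph{Lower bound.} Let $S_0=\{x\in W_n:\eta(x)\ne N\}$. Form the hierarchy for the metric $\max(|x_1|,|x_2|^{1/2})$ in which every island is removed. Take $\ell_0$ large depending on $N$, and let $p_N=L_0^{-10}$. By Lemma \ref{lem:islands} and Borel--Cantelli, almost surely $S_J=\emptyset$ for all large $n$.

Let $\pi_j:\Z\to\R$ be even, with $\pi_j(0)=0$ and second difference $\one_{[-L_j,L_j]}$. For an island $I$ of level $j$, put
\[
H_I(x_I+x)=N\,\pi_j(x_1)\,\chi(x_1/r_j)\,\chi(x_2/r_j^2).
\]
Then
\[
\Delta_1H_I\ge N\one_I-CN/\ell_j,\qquad|\nabla_2H_I|\le CN/\ell_j,\qquad0\le H_I\le CNL_jr_j.
\]
The supports for distinct islands of the same level are far apart. Hence $H=\sum_IH_I$ satisfies
\[
\Delta_1H\ge N\one_{S_0}-\tfrac12,\qquad|\nabla_2H|<\tfrac12,\qquad0\le H\le n.
\]

We apply Lemma \ref{lem:sub} to
\[
f(x)=u_0(x)-n^2g(x_1/n)+\tfrac12x_2+H(x).
\]
The term $x_2/2$ ensures that $\lfloor\nabla_2f\rfloor=\nabla_2u_0$. So the vertical term in the lemma equals $-(N-4)$. The horizontal term is at least $\lfloor\Delta_1f\rfloor\ge-2+N\one_{S_0}$. Since $\eta+N\one_{S_0}\ge N$ in $W_n$, the hypothesis of the lemma holds. We conclude that
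\[
v_n\ge f-\max_{\partial W_n}f\ge n^2\bar v(\cdot/n)-O(n),
\]
which completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:threshold}}

Let $\epsilon'=\epsilon/3$. Choose $h_0$ so large that Theorem \ref{thm:strong} and Lemma \ref{lem:elliptic} apply, with $\epsilon'$, whenever $\zeta\ge-1$. Smaller values of $\zeta$ are handled by monotonicity of the odometer.

Write $\Phi(\zeta)=\bar F_\eta(0)$. A Poisson$(t)$ variable dominates a Bernoulli$(1-e^{-t})$ variable. Applying \eqref{eq:monotone} along finer and finer subdivisions gives
\[
\Phi(\zeta+t)\ge\Phi(\zeta)+(1-\epsilon')t\qquad\text{for }t\ge0,\ \zeta\ge-1.
\]
By \eqref{eq:trace}, $\Phi(\zeta)>0$ for $\zeta>3$. Also $\Phi(0)\le0$. Otherwise, at $\zeta=0$ we would have $\bar v>0$ in $W$. A site which has toppled has nonnegative height, so $\Delta\bar v=s\ge0$, contradicting the maximum principle. Hence there is $\zeta_c\in[0,3]$ with
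\[
\Phi(\zeta)<0\ \text{ for $\zeta<\zeta_c$},\qquad\Phi(\zeta)\ge(1-\epsilon')(\zeta-\zeta_c)\ \text{ for $\zeta>\zeta_c$}.
\]

The odometers in the squares $Q_m$ increase to the odometer on $\Z^2$. The latter is either finite everywhere or infinite everywhere \cite{FMR}, and each alternative has probability zero or one by ergodicity. For part (2), cover the torus by a bounded number of squares $Q_{n/20}(x_i)$.

\emph{Below the threshold.} If $\zeta<\zeta_c$, then $\bar v=0$, which gives (3). Moreover $\delta\Id\in\Gamma_\eta$ for some $\delta>0$.

For (1), take $u=\frac\delta2|x|_2^2+o(n^2)$ stabilizing in $Q_n$. For $p\in\Z^2$ with $|p|\le\delta n/4$, the function $u(x)-p\cdot x$ attains its minimum at some $x_p\in Q_{n/2}$. By least action, the odometer in $Q_m(x_p)$ vanishes at $x_p$ for every $m\le n/2$. Since $\Delta u\le3-h$, each site equals $x_p$ for at most $(4-h)^2$ slopes $p$. By the ergodic theorem, the odometer in $Q_m$ vanishes at the origin with probability bounded below uniformly in $m$. Letting $m\to\infty$ proves (1).

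For (2), with probability tending to one, each $Q_{n/4}(x_i)$ carries a stabilizing function $u_i=\frac\delta2|x-x_i|_2^2+o(n^2)$. At every site, some $u_i$ is at most $(\frac{\delta}{400}+o(1))n^2$. On the boundary of its own square, each $u_i$ is at least $(\frac{\delta}{32}-o(1))n^2$. So $\min_iu_i$ is stabilizing on the whole torus.

\emph{Above the threshold.} If $\zeta>\zeta_c$, then $\bar v>0$ for a square domain, which gives (1). Also, with probability tending to one, the odometer in each $Q_{n/4}(x_i)$ is positive on $Q_{n/20}(x_i)$. A stabilizing function on the torus, normalized to have minimum zero, would dominate all these odometers. This is impossible, which gives (2).

For (3), estimate \eqref{eq:elliptic} gives $|\Delta\bar v+\Phi(\zeta)|\le\epsilon'|D^2\bar v|$. On a square, expansion in a sine series shows that $\|D^2\bar v\|_{L^2}\le\|\Delta\bar v\|_{L^2}$. With normalized Lebesgue measure, it follows that $\|\Delta\bar v+\Phi(\zeta)\|_{L^2}\le2\epsilon'\Phi(\zeta)$. The average of $s=\zeta+\Delta\bar v$ is therefore at most
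\[
\zeta-(1-2\epsilon')\Phi(\zeta)\le\zeta_c+\epsilon(\zeta-\zeta_c),
\]
as claimed. \qed

\section{Concluding remarks}\label{sec:remarks}

\subsection{Other sandpiles}
Lemma \ref{lem:viscosity} and the regularity argument in Section \ref{sec:strong} are local, so they apply to the other scaling limits in \cite{BR}. Under strong disorder, the density of the free boundary sandpile is locally H\"older continuous in $W$ wherever the limiting odometer is positive. The same holds, away from the source, for the single source sandpile on a strongly disordered background.

Theorem \ref{thm:coupling} is unaffected by adding the same independent field to $\eta$ and $\eta'$. The rest of the proof of Theorem \ref{thm:strong} uses independence only through stationarity and ergodicity. So the theorem also holds for any stationary ergodic sandpile, bounded below and square integrable, to which independent i.i.d.\ noise with $\kappa\le\kappa_0$ has been added.

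\subsection{Intermediate disorder}
Our value of $\kappa_0$ is extremely small, and we do not know whether there is a single transition point in the binomial example. To settle the conjectures of \cite{FLW} by this route, one would need to show that the Poisson sandpile near density $17/8$ lies in the uniformly elliptic phase. We also do not know whether $\bar F_\eta$ is differentiable in that phase.

\subsection{Higher dimensions}
For $d\ge3$, the cost $\lambda^{d-2}$ of cutting off a linear function grows with the scale, and the trials in Section \ref{sec:coupling} no longer have a uniform chance of success. We suspect that the obstruction is real, and that the effective operator of the Poisson sandpile on $\Z^d$, $d\ge3$, fails to be uniformly elliptic however large the mean is. We have no proof of this.

\begin{thebibliography}{KLSS26}

\bibitem[BTW87]{BTW} P. Bak, C. Tang, and K. Wiesenfeld, \emph{Self-organized criticality: an explanation of the $1/f$ noise}, Phys. Rev. Lett. \textbf{59} (1987), 381--384.

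\bibitem[BR21]{BR} A. Bou-Rabee, \emph{Convergence of the random Abelian sandpile}, Ann. Probab. \textbf{49} (2021), 3168--3196.

\bibitem[CC95]{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

\bibitem[CDH26]{CDH} A. Cipriani, B. Dan, and R. S. Hazra, \emph{Localisation and delocalisation of the integer-valued membrane model}, arXiv:2610.41925.

\bibitem[Dha90]{Dhar} D. Dhar, \emph{Self-organized critical state of sandpile automaton models}, Phys. Rev. Lett. \textbf{64} (1990), 1613--1616.

\bibitem[DRS12]{DRS} B. Durand, A. Romashchenko, and A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. \textbf{78} (2012), 731--764.

\bibitem[FLP10]{FLP} A. Fey, L. Levine, and Y. Peres, \emph{Growth rates and explosions in sandpiles}, J. Stat. Phys. \textbf{138} (2010), 143--159.

\bibitem[FLW10]{FLW} A. Fey, L. Levine, and D. B. Wilson, \emph{Approach to criticality in sandpiles}, Phys. Rev. E \textbf{82} (2010), 031121; arXiv:1001.3401.

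\bibitem[FMR09]{FMR} A. Fey, R. Meester, and F. Redig, \emph{Stabilizability and percolation in the infinite volume sandpile model}, Ann. Probab. \textbf{37} (2009), 654--675.

\bibitem[FS81]{FS} J. Fr\"ohlich and T. Spencer, \emph{The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas}, Comm. Math. Phys. \textbf{81} (1981), 527--602.

\bibitem[GS20]{GS} C. Garban and A. Sep\'ulveda, \emph{Statistical reconstruction of the Gaussian free field and KT transition}, arXiv:2002.12284.

\bibitem[GT01]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[HJL19]{HJL} R. D. Hough, D. C. Jerison, and L. Levine, \emph{Sandpiles on the square lattice}, Comm. Math. Phys. \textbf{367} (2019), 33--87.

\bibitem[KLSS26]{KLSS} N. Kalinin, E. Lupercio, H. Serrano, and M. Shkolnikov, \emph{Many-point tropical relaxation and the Monge--Amp\`ere equation}, arXiv:2607.25878.

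\bibitem[LL10]{LL} G. F. Lawler and V. Limic, \emph{Random walk: a modern introduction}, Cambridge Univ. Press, 2010.

\bibitem[Lev15]{Lev} L. Levine, \emph{Threshold state and a conjecture of Poghosyan, Poghosyan, Priezzhev and Ruelle}, Comm. Math. Phys. \textbf{335} (2015), 1003--1017.

\bibitem[LPS16]{LPS16} L. Levine, W. Pegden, and C. K. Smart, \emph{Apollonian structure in the Abelian sandpile}, Geom. Funct. Anal. \textbf{26} (2016), 306--336.

\bibitem[LPS17]{LPS17} L. Levine, W. Pegden, and C. K. Smart, \emph{The Apollonian structure of integer superharmonic matrices}, Ann. of Math. \textbf{186} (2017), 1--67.

\bibitem[Num78]{Num} E. Nummelin, \emph{A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete \textbf{43} (1978), 309--318.

\bibitem[PS13]{PS} W. Pegden and C. K. Smart, \emph{Convergence of the Abelian sandpile}, Duke Math. J. \textbf{162} (2013), 627--642.

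\bibitem[SD11]{SD} T. Sadhu and D. Dhar, \emph{The effect of noise on patterns formed by growing sandpiles}, J. Stat. Mech. (2011), P03001; arXiv:1012.4809.

\end{thebibliography}

\end{document}
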